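\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Ent}{Ent}

\title{Time correlation exponents for attractive particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
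\maketitle

\begin{abstract}
Ferrari and Spohn predicted universal power laws for the two-time correlation of a growing interface in the KPZ class. The existing proofs concern exactly solvable last passage and polymer models. We prove the step initial condition exponents for every attractive nearest-neighbor particle system on $\Z$ with bounded occupation numbers and product stationary measures, along any characteristic in the rarefaction fan at which the flux is curved. The correlation of the heights at times $s<t$ is of order $(s/t)^{1/3}$ when $s\le t/2$, and differs from $1$ by order $((t-s)/t)^{2/3}$ when $s\ge t/2$. The second law also holds for flat and stationary data. The bounds are uniform once $s$ and $t-s$ exceed a constant, and in this form they are new even for the asymmetric simple exclusion process. We assume no integrability, variational formula or microscopic concavity. The main tool is a comparison principle between the process and local equilibrium measures that is accurate to order $t^{1/3}$.
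\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Universality in driven particle systems}

A conservative particle system on $\Z$ can be viewed as a growing interface, whose height over a bond counts the particles that have crossed it. The theory of Kardar, Parisi and Zhang \cite{KPZ} predicts that the jump rates matter very little for the fluctuations of this interface. Whenever the macroscopic flux has nonzero curvature, the height at time $t$ should fluctuate on the scale $t^{1/3}$ and be correlated over distances of order $t^{2/3}$.

The prediction extends to the memory of the interface, that is, to the dependence between its heights at two different times. This paper establishes the exponents that govern this dependence for a class of systems defined by structural assumptions alone. Section \ref{s:methods} reviews the available techniques, and Section \ref{s:problem} describes the problem and its history.

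\subsection{Methods for fluctuation bounds}\label{s:methods}

\subsubsection{Exact solvability}
Special choices of rates have an algebraic structure that gives access to scaling limits. For the asymmetric simple exclusion process (ASEP), this line of work led to convergence to the directed landscape \cite{ACH}.

\subsubsection{Path decompositions}
In last passage percolation (LPP) and in polymer models, the height is a maximum or a sum over paths. Splitting the paths at an intermediate time relates the heights at two times, and one-point estimates then localize the splitting point. A general particle system has no such representation.

\subsubsection{Stationary couplings}
Cator and Groeneboom \cite{CG} obtained the exponent $1/3$ by comparing stationary processes of nearby densities, and Bal\'azs and Sepp\"al\"ainen \cite{BS} did so for ASEP. An identity of Rains \cite{Rains}, as developed by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, upgrades such comparisons to exponential estimates. These methods reach some non-integrable models: deposition processes \cite{BKS}, interacting diffusions \cite{LNS} and lattice recursions \cite{KSZ}. Each of those works concerns the height at a single time, and each needs a microscopic concavity or convexity property of the dynamics.

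\subsubsection{The approach taken here}
We start the process from a product measure whose density varies slowly in space, and follow it against a moving family of such measures. The error is computed as in the relative entropy method of Yau \cite{Yau}, but we test it only against monotone functions of the height. The discrete derivatives of such a function form a measure of bounded mass. After two summations by parts, the error becomes the average of a random walk against this measure. If the mean profile is a strict supersolution of the limiting Hamilton--Jacobi equation, the walk has a parabolic drift, and the accumulated error is of order $t^{1/3}$. For a constant density the computation reduces to an identity of the type in \cite{Rains,EJS}.

\subsection{The two-time problem}\label{s:problem}

Let $X_t$ be the height at time $t$ along a characteristic. For interfaces grown from a seed, simulations \cite{Singha} and experiments \cite{TS} found that $\Cov(X_s,X_t)$ does not tend to zero as $t\to\infty$ with $s$ fixed. Ferrari and Spohn \cite{FS} formulated the expected behavior. For step initial data, it is
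\begin{equation}\label{FSlaw}
\Corr(X_s,X_t)\asymp (s/t)^{1/3}\quad(s\ll t),\qquad
1-\Corr(X_s,X_t)\asymp (1-s/t)^{2/3}\quad (t-s\ll t).
\end{equation}
The second law should hold for flat and stationary data too, and both should be independent of the model.

\subsubsection{Earlier rigorous results}
For exponential LPP, which is equivalent to the totally asymmetric exclusion process, \eqref{FSlaw} was proved by Ferrari and Occelli \cite{FO} in the scaling limit and by Basu and Ganguly \cite{BG} at finite size. Basu, Ganguly and Zhang \cite{BGZ} treated flat data. Corwin, Ghosal and Hammond \cite{CGH} proved \eqref{FSlaw} for the KPZ equation, and Basu, Sepp\"al\"ainen and Shen \cite{BSS} for the inverse-gamma polymer. Aging in several solvable stationary models is studied in \cite{DMO}. All these models are exactly solvable and have a path representation.

A scaling limit, such as that of \cite{ACH} or those recently announced for percolation models (see \cite[Section 1.1]{KSZ}), describes the regime in which $s/t$ is fixed as $t\to\infty$. It gives no information when $s$ or $t-s$ stays bounded, or grows more slowly than $t$. In particular it does not yield the persistence of covariance observed in \cite{Singha,TS}.

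\subsubsection{Our work: correlations without solvability}
Theorems \ref{t:near} and \ref{t:far} prove \eqref{FSlaw} over the full range of times for attractive nearest-neighbor systems with bounded occupation and product stationary measures. To our knowledge they are the first two-time bounds of this kind for KPZ models that are not exactly solvable. We also prove that $\Var X_t\asymp t^{2/3}$ in this class without the microscopic concavity hypothesis of \cite{BKS}.

Two steps adapt known arguments. In Section \ref{s:local} we bound the spatial increments of the height by stationary random walks, as in \cite{CP,BSS}. In Section \ref{s:near} we bound $1-\Corr$ from below by a conditional variance, as in \cite{BG,BSS}. For distant times, those papers localize paths by means of barrier events. Here we instead sandwich the interface at time $s$ between a step and an independent copy of itself at a later time. Positive association then gives the lower bound on the covariance.

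We do not treat unbounded occupation numbers, or the different exponent expected for flat data when $s\ll t$.

\subsection{Organization of the paper}

Section \ref{s:main} defines the model and states the results. Section \ref{s:prelim} collects coupling facts and one-time estimates. Section \ref{s:local} studies local fluctuations in space and time. Theorems \ref{t:near} and \ref{t:far} are proved in Sections \ref{s:near} and \ref{s:far}. The comparison principle is the subject of Section \ref{s:comp}, and Section \ref{s:onetime} deduces the one-time estimates from it. These last two sections do not use Sections \ref{s:local}--\ref{s:far}. Routine verifications are in the appendices.

The following symbols recur.
\begin{center}
\begin{tabular}{ll}
$h_t$, $g_t$ & the height, and its centered version in the moving frame\\
$X_t$ & the centered height $g_t(0)$ on the characteristic\\
$H$, $\cH$ & the flux, and the Hamiltonian in the moving frame\\
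$\Lambda_0$, $\Lambda_b$ & the step profile and its parabolic roundings\\
$\|Z\|_+$ & the exponential Orlicz norm of the positive part of $Z$\\
$V$ & a bound on the speed of propagation
\end{tabular}
\end{center}

\section{Main results}\label{s:main}

Fix an integer $K\ge1$ and consider configurations $\eta\in\{0,\dots,K\}^{\Z}$. A particle jumps from $x$ to $x+1$ at rate $p(\eta_x,\eta_{x+1})$, and from $x+1$ to $x$ at rate $q(\eta_x,\eta_{x+1})$. The rates vanish when the departure site is empty or the target site is full. We assume the following.

\begin{itemize}
\item[(A1)] \emph{Attractiveness.} The rate $p(i,j)$ is nondecreasing in $i$ and nonincreasing in $j$. The rate $q(i,j)$ is nonincreasing in $i$ and nondecreasing in $j$.
\item[(A2)] \emph{Product equilibrium.} There is a probability measure $\pi$ with full support on $\{0,\dots,K\}$ such that $\pi^{\Z}$ is stationary.
\end{itemize}

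Let $\pi_\theta(i)=e^{\theta i-A(\theta)}\pi(i)$ be the normalized tilts of $\pi$, with mean $\varrho(\theta)=A'(\theta)$. The measures $\pi_\theta^\Z$ are stationary as well (Section \ref{s:flux}). Let $J(\theta)$ be the mean of $p-q$ under $\pi_\theta^2$. The \emph{flux} is defined by $H(\varrho(\theta))=J(\theta)$ and $H(0)=H(K)=0$. It is continuous on $[0,K]$ and smooth in the interior. Fix a density $\rho\in(0,K)$ and put $v=H'(\rho)$.

\begin{itemize}
\item[(A3)] \emph{Curvature.} We have $H''(\rho)<0$, and $H(r)<H(\rho)+v(r-\rho)$ for all $r\in[0,K]\setminus\{\rho\}$.
\end{itemize}

Thus the ray $x=vt$ lies in the rarefaction fan of a step, and the limit shape is curved there. If $H''<0$ everywhere, every $\rho$ qualifies. An example is the partial exclusion process, with $p(i,j)=\mathsf p\,i(K-j)$, $q(i,j)=\mathsf q\,j(K-i)$ and $\mathsf p>\mathsf q\ge0$. Here $\pi$ is binomial and $H(r)=(\mathsf p-\mathsf q)r(K-r)$. The case $K=1$ is ASEP, and no exact solution is known for $K\ge2$. Assumptions (A1)--(A2) also cover the nearest-neighbor misanthrope processes with bounded occupation and product equilibria introduced in \cite{Coc}.

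The \emph{height} $h_t:\Z\to\R$ satisfies $h_t(x-1)-h_t(x)=\eta_x(t)$. The value $h_t(x)$ increases by one at each jump from $x$ to $x+1$, and decreases by one at each reverse jump. We observe
\[
X_t=h_t(\lfloor vt\rfloor)-wt,\qquad w=H(\rho)-v\rho .
\]
The \emph{step} initial condition is $h_0(x)=K\max(-x,0)$. More generally, call an initial condition \emph{regular} if it is independent of the dynamics, $h_0(0)=0$, and for each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{regular}
\Pp\Big(\inf_{y\in\Z}\big[h_0(y)+\rho y+\eps y^2/t\big]<-ut^{1/3}\Big)\le C_\eps e^{-u/C_\eps}\qquad(t\ge1,\ u>0).
\end{equation}
The step and the flat condition $h_0(x)=-\lfloor\rho x\rfloor$ are regular. So is the stationary condition of density $\rho$, by \eqref{ville} below.

In all three statements we assume (A1)--(A3). The constants depend only on the rates, on $\rho$, and on the $C_\eps$ in \eqref{regular}.

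\begin{theorem}\label{t:near}
For every regular initial condition there are positive constants $c,C,t_0$ such that $ct^{2/3}\le\Var X_t\le Ct^{2/3}$ for $t\ge t_0$, and
\[
1-C\Big(\frac{t-s}t\Big)^{2/3}\le\Corr(X_s,X_t)\le1-c\Big(\frac{t-s}t\Big)^{2/3}
\qquad\text{for } t/2\le s\le t-t_0 .
\]
\end{theorem}

\begin{theorem}\label{t:far}
For the step initial condition there are positive constants $c,C,t_0$ such that
\[
c\Big(\frac st\Big)^{1/3}\le\Corr(X_s,X_t)\le C\Big(\frac st\Big)^{1/3}
\qquad\text{for } t_0\le s\le t/2 .
\]
\end{theorem}

In terms of covariances, Theorem \ref{t:far} says that an early fluctuation is never forgotten.

\begin{corollary}\label{c:persist}
For the step initial condition there are positive constants $c,C,t_0$ such that, for every $s\ge t_0$,
\[
cs^{2/3}\le\inf_{t\ge2s}\Cov(X_s,X_t)\le\sup_{t\ge2s}\Cov(X_s,X_t)\le Cs^{2/3}.
\]
\end{corollary}

\section{Preliminaries on the particle system}\label{s:prelim}

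\subsection{Notation}

The letters $c,C$ denote positive constants whose values may change between occurrences. Put
\[
\|Z\|_+=\inf\{a>0:\E e^{\max(Z,0)/a}\le2\}.
\]
This quantity is subadditive, and $\Pp(Z>u)\le2e^{-u/\|Z\|_+}$ for $u>0$. A bound $\E e^{Z/a}\le C$, or $\Pp(Z>ua)\le Ce^{-cu}$ for all $u\ge1$, implies $\|Z\|_+\le C'a$.

Let $o_t=\lfloor vt\rfloor$ and
\[
g_t(y)=h_t(o_t+y)+\rho y-wt,\qquad\text{so that } X_t=g_t(0).
\]
A \emph{profile} is a real function on $\Z$ with increments in $\{\rho-K,\dots,\rho-1,\rho\}$. The process can be started from any profile $g_0$. Let $\F_s$ be its history up to time $s$.

Since $o_{s+T}-o_s-o_T\in\{0,1\}$, the profile $g_{s+T}$ is uniformly within $K$ of the time-$T$ profile of a process started from $g_s$. We call this \emph{restarting}. Also, for each $y$,
\begin{equation}\label{poisson}
|g_{s+T}(y)-g_s(y)|\le C(1+T)+N,
\end{equation}
where $N$ is Poisson with mean at most $CT$. This bound handles bounded times throughout.

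We use the following consequence of Hoeffding's lemma and the maximal inequality for nonnegative supermartingales. If the $\xi_i$ are independent with $|\xi_i|\le\beta$, and $S_n=\sum_{i\le n}(\xi_i-\E\xi_i)$, then
\begin{equation}\label{ville}
\Pp\Big(\sup_{n\ge0}\,[S_n-\lambda\beta^2n]>u\Big)\le e^{-2\lambda u}\qquad(\lambda,u>0).
\end{equation}

\subsection{The product measures and the flux}\label{s:flux}

Define the reversed rates
\[
p^*(i,j)=p(i+1,j-1)\frac{\pi(i+1)\pi(j-1)}{\pi(i)\pi(j)},\qquad
q^*(i,j)=q(i-1,j+1)\frac{\pi(i-1)\pi(j+1)}{\pi(i)\pi(j)},
\]
with value zero when an argument is out of range. Let $D=p^*+q^*-p-q$, which has mean zero under $\pi^2$. Stationarity of $\pi^\Z$ says that $\sum_x\E[D(\eta_x,\eta_{x+1})f]=0$ for every local $f$.

Taking $f=f_0(\eta_0)f_1(\eta_1)$ with centered factors shows that $D$ is a sum of two centered one-variable functions. Taking $f=f_0(\eta_0)$ shows that these two functions are opposite. Hence there is $G$ with
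\begin{equation}\label{gradient}
p^*(i,j)+q^*(i,j)-p(i,j)-q(i,j)=G(i)-G(j).
\end{equation}
The reversed rates do not change when $\pi$ is tilted, so every $\pi_\theta^\Z$ is stationary. From now on we replace $\pi$ by the tilt that has mean $\rho$, so that $\varrho(0)=\rho$.

In the moving frame, the limiting equation for $g$ is $\partial_tg+\cH(\partial_yg)=0$, where $\cH(u)=H(\rho)-vu-H(\rho-u)$. By (A3),
\begin{equation}\label{curv}
cu^2\le\cH(u)\le Cu^2\quad(\rho-K\le u\le\rho),\qquad \kappa:=-\tfrac1{24}H''(\rho)\varrho'(0)^2>0 .
\end{equation}

\subsection{The basic coupling}

Attach to each bond and direction a Poisson process of marks in $[0,\infty)\times[0,\max(p,q)]$, where the maximum is over all arguments. At a mark $(t,U)$ the jump is performed if its rate is at least $U$. All initial conditions are driven by the same marks. The following standard facts are verified in Appendix \ref{a:coupling}.

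\begin{lemma}\label{l:coupling}
\begin{enumerate}
\item[(a)] The evolution commutes with adding constants, and $g_0\le g_0'$ implies $g_t\le g_t'$.
\item[(b)] Suppose $g^1$ starts from a translate of the step, $g$ is arbitrary, and $f=g_t^1-g_t$. Then there are no $i<j$ with $f(i)>f(i-1)$ and $f(j)<f(j-1)$.
\item[(c)] There is $V\ge1$ with the following property, for all $R_1\ge0$ and $T\ge1$. If two initial profiles agree for $|y|\le(R_1+V)T$, then with probability at least $1-Ce^{-cT}$ they agree at time $T$ for $|y|\le R_1T$.
\item[(d)] For step data, any two bounded nondecreasing functions of $h_t$ have nonnegative covariance.
\end{enumerate}
\end{lemma}

\subsection{Height estimates}\label{s:estimates}

The next three results are proved in Section \ref{s:onetime}.

\subsubsection{Envelopes for the step}
The step profile is $\Lambda_0(z)=\rho\max(z,0)+(K-\rho)\max(-z,0)$. Every profile $g$ satisfies $g\le g(0)+\Lambda_0$. For $b>0$ put
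\[
\Lambda(z)=\int_0^z\min\{\max\{u,\rho-K\},\rho\}\,du,\qquad \Lambda_b(z)=b\Lambda(z/b),\qquad \rho_*=\min(\rho,K-\rho).
\]
Then $\Lambda_b(z)\le z^2/(2b)$, with equality for $|z|\le\rho_*b$. For $|z|\ge Kb$, the function $\Lambda_b$ has the same slope as $\Lambda_0$. Since $\partial_b\Lambda_b(z)=-\frac12\Lambda'(z/b)^2$, for fixed $0\le b<b'$ we have
\begin{equation}\label{Lgap}
\Lambda_b(z)-\Lambda_{b'}(z)\ge c\min(z^2,1).
\end{equation}

\begin{theorem}\label{t:env}
There are $b>0$ and $B\ge2b$ such that, for step data and $t\ge1$,
\[
\Big\|\sup_y\,[g_t(y)-\Lambda_{bt}(y)]\Big\|_++\Big\|\sup_y\,[\Lambda_{Bt}(y)-g_t(y)]\Big\|_+\le Ct^{1/3}.
\]
\end{theorem}

\subsubsection{Evolution from a shallow parabola}

\begin{proposition}\label{p:para}
Fix $R_1\ge0$. For all sufficiently small $\eps>0$ and all $d>0$ there are $C,T_0$ such that the following holds for $T\ge T_0$. If $g_0$ is deterministic and $g_0(y)\ge-\eps y^2/T$ for $|y|\le(R_1+V)T$, then
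\[
\E\exp\Big(dT^{-1/3}\max_{|y|\le R_1T}\big[-g_T(y)-4\eps y^2/T\big]\Big)\le C .
\]
\end{proposition}

\subsubsection{Lower bound for the left tail}

\begin{proposition}\label{p:tail}
For every $M>0$ there are $c_M,t_M>0$ such that, for step data,
\[
\Pp(X_t\le-Mt^{1/3})\ge c_M\qquad(t\ge t_M).
\]
\end{proposition}

\subsubsection{Regular data and the variance}
Regular data lie below the step. Hence Theorem \ref{t:env} gives the first bound below. Proposition \ref{p:para} with $R_1=1$, together with \eqref{regular}, gives the second. For each $\eps>0$ and $t\ge1$,
\begin{equation}\label{regenv}
\Big\|\sup_y\Big[g_t(y)-\frac{y^2}{2bt}\Big]\Big\|_+\le Ct^{1/3},\qquad
\Big\|\max_{|y|\le t}\Big[-g_t(y)-\frac{\eps y^2}t\Big]\Big\|_+\le C(\eps)t^{1/3}.
\end{equation}
In particular $\|X_t\|_2\le C(1+t)^{1/3}$. By monotonicity, Proposition \ref{p:tail} also holds for regular data. Applying it with $Mt^{1/3}\ge|\E X_t|+t^{1/3}$ gives
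\begin{equation}\label{variance}
ct^{2/3}\le\Var X_t\le Ct^{2/3}\qquad(t\ge t_0).
\end{equation}

\section{Local fluctuations}\label{s:local}

In this section the initial condition is regular. We first compare the spatial increments with a random walk. An arbitrary profile can cross a stationary one many times, so we pass through an intermediate step process.

\begin{proposition}\label{p:space}
For $t\ge1$, $0<\lambda\le K$ and $u>0$,
\[
\Pp\Big(g_t(y)-g_t(0)<-\lambda|y|-\frac{3y^2}t-u\ \text{ for some }|y|\le t\Big)\le Ce^{-c\lambda^2t^{2/3}}+2e^{-c\lambda u}.
\]
\end{proposition}

\begin{proof}
We treat $y\ge0$. The argument for $y\le0$ is its mirror image. Fix $\eps>0$ small in terms of $b,B$, and then fix $c_0>0$ small. Put
\[
n=\lfloor c_0\lambda t\rfloor,\qquad k=\lceil\sqrt\eps\,n\rceil,\qquad \sigma=\frac{8n}{bt}.
\]
We may assume that $\lambda t^{1/3}$ is large, since otherwise the bound is trivial. Then $k\le n/2$, $k^2\le2\eps n^2$ and $\sigma\ge c\lambda$. The choice of $c_0$ ensures $n\le t$, $2n\le\rho_*Bt$, $2\sigma\le\lambda$ and $\rho+\sigma<K$.

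Let $g^1$ start from $\Lambda_0(\cdot-n)$, and let $g^2$ be stationary with density $\rho+\sigma$. By Theorem \ref{t:env} and \eqref{regenv}, outside an event of probability $C\exp(-cn^2t^{-4/3})$ we have
\begin{align}
\frac{(y-n)^2}{2Bt}-\frac{\eps n^2}t&\le g^1_t(y)\le\frac{(y-n)^2}{2bt}+\frac{\eps n^2}t&&(|y|\le n),\label{good1}\\
-\frac{\eps y^2}t-\frac{\eps n^2}t&\le g_t(y)\le\frac{y^2}{2bt}+\frac{\eps n^2}t&&(|y|\le t).\label{good2}
\end{align}
For $k\le y\le t$, \eqref{good2} already gives $g_t(y)-g_t(0)\ge-3y^2/t$, because $y^2\ge\eps n^2$.

Next, for small $\eps$,
\[
g_t^1(n)-g_t^1(k)\le\Big(2\eps-\frac1{8B}\Big)\frac{n^2}t<-\Big(3\eps+\frac\eps b\Big)\frac{n^2}t\le g_t(n)-g_t(k).
\]
So $g_t^1-g_t$ decreases somewhere to the right of $k$. By Lemma \ref{l:coupling}(b), it is nonincreasing on $[0,k]$.

The increments of $g^2_t$ are independent and bounded, with mean $-\sigma$. By \eqref{good1} and Hoeffding's inequality,
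\[
g_t^1(-n)-g_t^1(0)\le\frac{3n^2}{bt}<\frac{\sigma n}2\le g_t^2(-n)-g_t^2(0)
\]
outside a further event of probability $e^{-c\sigma^2n}\le e^{-c\lambda^2t^{2/3}}$. So $g_t^1-g_t^2$ increases somewhere to the left of $0$, and is therefore nondecreasing on $[0,\infty)$.

Combining the two comparisons,
\[
g_t(y)-g_t(0)\ge g_t^1(y)-g_t^1(0)\ge g_t^2(y)-g_t^2(0)\qquad(0\le y\le k).
\]
By \eqref{ville}, the right side is at least $-2\sigma y-u$ for all $y\ge0$, except with probability $e^{-c\sigma u}$.
\end{proof}

We now turn to increments in time. Let $X'_r$ denote the centered height after time $r$ of a step process started at time $t$ from site $o_t$. It is independent of $\F_t$. Since $g_t\le X_t+\Lambda_0$, restarting gives
\begin{equation}\label{subadd}
X_{t+r}-X_t\le X'_r+K .
\end{equation}

\begin{theorem}\label{t:time}
For all $t\ge0$ and $r\ge1$ we have $\|X_{t+r}-X_t\|_2\le Cr^{1/3}$.
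\end{theorem}

\begin{proof}
Fix $\eps\le1$ and $T_0$ as in Proposition \ref{p:para} with $R_1=0$ and $d=1$. Let $c_1=\min(\eps/6,1/V)$. If $r\le T_0$, use \eqref{poisson}. If $r\ge c_1t$, use $\|X_t\|_2\le C(1+t)^{1/3}$ at both times. So assume $T_0\le r\le c_1t$.

The positive part of the increment is controlled by \eqref{subadd}. For the negative part, set
\[
\zeta=\max_{|y|\le Vr}\big[X_t-g_t(y)-\eps y^2/r\big]\in[0,KVr].
\]
Let $1\le M\le KVr^{2/3}$. Apply Proposition \ref{p:space} with $\lambda=c_2\sqrt M\,r^{-1/3}$ and $u=Mr^{1/3}/2$, where $c_2$ is so small that $\lambda\le K$ and $c_2^2\le\eps$. We have
\[
\lambda|y|+\frac{3y^2}t+u\le\frac{\eps y^2}r+\frac{\lambda^2r}{2\eps}+u\le\frac{\eps y^2}r+Mr^{1/3}.
\]
Hence $\Pp(\zeta>Mr^{1/3})\le Ce^{-cM}$, and $\|\zeta\|_+\le Cr^{1/3}$.

Conditionally on $\F_t$, the profile $g_t-X_t+\zeta$ satisfies the hypothesis of Proposition \ref{p:para} with $T=r$. Restarting gives $\|X_t-\zeta-X_{t+r}\|_+\le Cr^{1/3}$, which completes the proof.
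\end{proof}

\section{Proof of Theorem \ref{t:near}}\label{s:near}

The variance bound is \eqref{variance}. Let $r=t-s\in[t_0,t/2]$. By Theorem \ref{t:time},
\[
2\sqrt{\Var X_s\Var X_t}\,\big(1-\Corr(X_s,X_t)\big)\le\Var(X_t-X_s)\le Cr^{2/3}.
\]
With \eqref{variance}, this is the lower bound on the correlation.

For the upper bound we use the conditional variance argument of \cite{BG,BSS}. Since $X_s$ is $\F_s$-measurable,
\begin{equation}\label{condvar}
2\big(1-\Corr(X_s,X_t)\big)\ge1-\Corr(X_s,X_t)^2=\frac{\min_{\lambda\in\R}\Var(X_t-\lambda X_s)}{\Var X_t}\ge\frac{\E\Var(X_t\mid\F_s)}{\Var X_t}.
\end{equation}
Put $\Delta=X_t-X_s$. By Theorem \ref{t:time} and Markov's inequality, there is $C_1$ such that the $\F_s$-measurable event $\{\E[\Delta\mid\F_s]\ge-C_1r^{1/3}\}$ has probability at least $1/2$.

Consider the step process started at time $s$ from $o_s$. By Proposition \ref{p:tail}, if $t_0$ is large, the event $\{X'_r+K\le-(C_1+1)r^{1/3}\}$ has probability at least $c$. It is independent of $\F_s$. On the intersection of the two events, \eqref{subadd} gives $\Delta-\E[\Delta\mid\F_s]\le-r^{1/3}$. Thus $\E\Var(X_t\mid\F_s)\ge cr^{2/3}$, and \eqref{condvar} and \eqref{variance} finish the proof. \qed

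\section{Proof of Theorem \ref{t:far}}\label{s:far}

Here the initial condition is the step, and $t_0\le s\le t/2$. By \eqref{variance}, Theorem \ref{t:far} and Corollary \ref{c:persist} are both equivalent to $\Cov(X_s,X_t)\asymp s^{2/3}$. Put
\[
\alpha(t)=\E X_t,\qquad Y=\E[X_t\mid\F_s]-\alpha(t).
\]
Then $\Cov(X_s,X_t)=\Cov(X_s,Y)$. By Lemma \ref{l:coupling}(a), $Y$ is a nondecreasing function of $h_s$.

\subsection{Influence of the early interface}

\begin{lemma}\label{l:influence}
There is $C_2$, independent of $s$ and $t$, such that $Y\le X_s+C_2s^{1/3}$ and $\|Y\|_2\le C_2s^{1/3}$.
\end{lemma}

\begin{proof}
Let $u=t-s$, and let $\Gamma(g)$ be the mean of $X_u$ for the process started from the profile $g$. The map $\Gamma$ is nondecreasing and commutes with adding constants. By restarting,
\[
|Y+\alpha(t)-\Gamma(g_s)|\le K,\qquad |\E\,\Gamma(g_{s'})-\alpha(s'+u)|\le K\quad(s'\ge0).
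\]
Since $g_s\le X_s+\Lambda_0$, we have $\Gamma(g_s)\le X_s+\alpha(u)$. Theorem \ref{t:time} gives $|\alpha(u)-\alpha(t)|\le Cs^{1/3}$. This proves the first claim.

For a lower bound on $Y$, put $s'=Bs/b\ge2s$ and let $g'$ be an independent step process. The lower envelope at time $s$ equals the upper envelope at time $s'$. Define
\[
\xi=\sup_y\,[\Lambda_{Bs}(y)-g_s(y)],\qquad \xi'=\sup_y\,[g'_{s'}(y)-\Lambda_{bs'}(y)].
\]
Then $g_s+\xi\ge g'_{s'}-\xi'$ everywhere, so $\Gamma(g_s)+\xi\ge\Gamma(g'_{s'})-\xi'$. Average over $g'$ and use Theorem \ref{t:env} to get
\[
\Gamma(g_s)+\xi\ge\alpha(s'+u)-Cs^{1/3}.
\]
The times $s'+u$ and $t$ differ by $s'-s\le Cs$. By Theorem \ref{t:time} once more, $Y\ge-\xi-Cs^{1/3}$. Since $\|\xi\|_+$ and $\|X_s\|_2$ are at most $Cs^{1/3}$, the second claim follows.
\end{proof}

The Cauchy--Schwarz inequality now gives $\Cov(X_s,X_t)\le Cs^{2/3}$.

\subsection{Lower bound on the covariance}

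Hoeffding's covariance identity \cite[Lemma 2]{Leh} states that
\[
\Cov(X_s,Y)=\iint_{\R^2}\big[\Pp(X_s\le x,\,Y\le y)-\Pp(X_s\le x)\Pp(Y\le y)\big]\,dx\,dy .
\]
By Lemma \ref{l:coupling}(d), the integrand is nonnegative everywhere.

Let $L=C_2s^{1/3}$, and restrict the integral to $x\in[-5L,-4L]$ and $y\in[-3L,-2L]$. There, by Lemma \ref{l:influence}, $X_s\le x$ implies $Y\le y$. The integrand therefore equals
\[
\Pp(X_s\le x)\,\Pp(Y>y)\ge\Pp(X_s\le-5L)\,\Pp(Y>-2L).
\]
The first factor on the right is bounded below by Proposition \ref{p:tail}, if $t_0$ is large. The second is at least $3/4$ by Chebyshev's inequality. Hence $\Cov(X_s,X_t)\ge cL^2$. \qed

\section{Comparison with local equilibrium}\label{s:comp}

\subsection{Subsolutions and supersolutions}

Call a smooth function $\varphi(\tau,z)$ on $[0,1]\times\R$ \emph{admissible} if, for some $\delta>0$ and $R\ge2$,
\[
\varphi(\tau,0)=\varphi_z(\tau,0)=0,\qquad \delta\le\rho-\varphi_z\le K-\delta,
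\]
and $\varphi_z$ is constant on each of the sets $[0,1]\times[R-1,\infty)$ and $[0,1]\times(-\infty,1-R]$. Put
\[
\cD=\varphi_\tau+\cH(\varphi_z),\qquad a=\sup|\varphi_{zz}|+\sup|\varphi_{z\tau}| .
\]
An admissible $\varphi$ is a \emph{supersolution} if $\cD\ge\gamma z^2$ for $|z|\le R$, for some $\gamma>0$. It is a \emph{subsolution} if $\cD\le-\gamma z^2$ there. Below, $C_\delta$ depends only on the model, $\rho$ and $\delta$, while $C_\varphi$ may depend on all of $\varphi$.

Fix $d\ne0$, let $T$ be large, and set $\vt=dT^{-1/3}$. Define $\Theta$ by $\varrho(\Theta)=\rho-\varphi_z$, and let
\[
\theta_x(s)=\Theta\Big(\frac sT,\frac{x-vs}T\Big),\qquad 0\le s\le T .
\]
For a site $o$, let $\nu_s^o$ be the law of the height function with $h(o)=0$ and independent occupation variables $\eta_x\sim\pi_{\sigma_x}$, where
\[
\sigma_x=\theta_x(s)-\vt/2\quad(x\le o),\qquad \sigma_x=\theta_x(s)+\vt/2\quad(x>o).
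\]
Let $\mu_s$ be the law of the profile $y\mapsto h(o_s+y)+\rho y$ under $\nu_s^{o_s}$. Finally, write $\cE_\vt[Z]=\vt^{-1}\log\E e^{\vt Z}$. This is nondecreasing in $Z$ for either sign of $\vt$.

\begin{proposition}\label{p:comp}
Let $Z$ be a nondecreasing function of finitely many values of a profile, with $Z(g+c)=Z(g)+c$ for all $c\in\R$. Start the process from $g_0\sim\mu_0$, and let $\hat g\sim\mu_T$. For $T\ge T_0(\varphi,d)$,
\[
\pm\Big(\cE_\vt[Z(g_T)]-\cE_\vt[Z(\hat g)]+\kappa\vt^2T\Big)\le C_\delta\frac{a^2}\gamma\vt^2T+C_\varphi T^{1/3},
\]
with the sign $+$ for a supersolution and $-$ for a subsolution.
\end{proposition}

\begin{proof}
Take $T$ so large that $1/T\le|\vt|\le1/2$ and $\vt^4T\le1$. Error terms $O(\cdot)$ without a subscript may depend on $\varphi$ but not on $d$.

Let $P_t$ and $\mathcal L$ be the semigroup and generator of the height process. Put
\[
f(h)=\exp\big(\vt Z(h(o_T+\cdot)+\rho\,\cdot)\big),\qquad \Psi_s=P_{T-s}f,\qquad W(s)=\nu_s^{o_s}(\Psi_s).
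\]
Then
\begin{equation}\label{goal}
\cE_\vt[Z(g_T)]-\cE_\vt[Z(\hat g)]=\vt^{-1}\log\frac{W(0)}{W(T)}-wT .
\end{equation}
By Lemma \ref{l:coupling}(a), the function $\vt^{-1}\log\Psi_s$ is nondecreasing and commutes with adding constants. We will use no other information about its shape.

\smallskip
\emph{Step 1: moving the pinned site.} Write $\bar\varrho$ and $\bar J$ for the averages of $\varrho$ and $J$ over $[-|\vt|/2,|\vt|/2]$. For a given $\eta$, the height pinned at $o+1$ exceeds the height pinned at $o$ by $\eta_{o+1}$. Therefore
\[
\nu_s^{o+1}(\Psi_s)=\exp\big(A(\theta_{o+1}+\vt/2)-A(\theta_{o+1}-\vt/2)\big)\,\nu_s^o(\Psi_s).
\]
Near $o_s$ we have $\theta_x=O(1/T)$. Hence the jumps of $\vt^{-1}\log W$, which occur when $o_s$ changes, add up to $vT\bar\varrho+O(1)$.

\smallskip
\emph{Step 2: the derivative between jumps.} Fix $s$ and abbreviate $o=o_s$, $\nu=\nu_s^o$, $\Psi=\Psi_s$ and $\tau=s/T$. Put $a_x=\theta_x-\theta_{x+1}$ and
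\[
B_x=(e^{a_x}-1)p^*(\eta_x,\eta_{x+1})+(e^{-a_x}-1)q^*(\eta_x,\eta_{x+1}).
\]
A change of variables gives
\[
\nu\big(p(\eta_x,\eta_{x+1})\Psi(h+\ind_{\{x\}})\big)=e^{a_x}\nu\big(p^*(\eta_x,\eta_{x+1})\Psi\big).
\]
This holds also for $x=o$: the factor $e^\vt$ from raising $h(o)$ cancels the jump of size $\vt$ in the parameters $\sigma_x$. The same identity holds for left jumps, with $q$, $q^*$ and $e^{-a_x}$.

Let $\bar G(\sigma)$ be the mean of $G$ under $\pi_\sigma$. Summing over $x$ and using \eqref{gradient},
\begin{equation}\label{adjoint}
\nu(\mathcal L\Psi)=\nu\Big(\Psi\Big[\bar G(\sigma_{-\infty})-\bar G(\sigma_{+\infty})+\sum_xB_x\Big]\Big).
\end{equation}
Only finitely many $B_x$ are nonzero. This computation is immediate when $\Psi=e^{\vt h(o)}\psi(\eta)$ with $\psi$ local. On functions of this form, $\mathcal L$ acts on $\psi$ as the particle generator plus a bounded operator. Local functions are therefore a core \cite[Theorem I.3.9]{Lig}, and \eqref{adjoint} extends to $\Psi_s$.

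Let $\tilde\E$ denote expectation under $\Psi\nu/\nu(\Psi)$. Since $\partial_s\Psi_s=-\mathcal L\Psi_s$, we obtain
\begin{equation}\label{deriv}
-\frac{W'(s)}{W(s)}=\tilde\E F,\qquad
F=\bar G(\sigma_{-\infty})-\bar G(\sigma_{+\infty})+\sum_xB_x-\sum_x\dot\theta_x\big(\eta_x-\varrho(\sigma_x)\big).
\end{equation}

We compute $\nu(F)$. Under $\pi_\sigma\otimes\pi_{\sigma'}$, the function $e^{\sigma-\sigma'}p^*+e^{\sigma'-\sigma}q^*-p-q$ has mean zero. By \eqref{gradient}, this gives $\nu(B_x)=\bar G(\sigma_{x+1})-\bar G(\sigma_x)$ for $x\ne o$. Differentiating the same two-site identity at $\sigma=\sigma'$ gives $\bar G'=-J$, because $p^*-q^*$ has mean $J$ in equilibrium. The sum therefore telescopes:
\begin{equation}\label{meanF}
\nu(F)=\int_{\theta_o-\vt/2}^{\theta_{o+1}+\vt/2}J(\sigma)\,d\sigma+\nu(B_o)=\vt\bar J+O(|\vt|/T).
\end{equation}
The last equality uses $\nu(B_o)=a_oJ(0)+O(|\vt|/T)$.

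\smallskip
\emph{Step 3: summation by parts in the occupation variables.} Write $F-\nu(F)=\sum_xF_x$, where $F_x=\nu(F\mid\eta_{\le x})-\nu(F\mid\eta_{<x})$. Each $F_x$ depends only on $(\eta_{x-1},\eta_x)$ and is centered in $\eta_x$. Define
\[
\psi_x(\eta)=\frac1{\pi_{\sigma_x}(\eta_x)}\sum_{i>\eta_x}\pi_{\sigma_x}(i)\,F_x(\eta_{x-1},i),
\]
which vanishes when $\eta_x=K$. For $\eta_x<K$, let $\partial_x\Psi$ be the change in $\Psi$ when a particle is added at $x$ with $h(o)=0$ kept fixed. Otherwise set $\partial_x\Psi=0$. Interchanging two finite sums gives $\nu(F_x\Psi)=\nu(\psi_x\,\partial_x\Psi)$. With $u_x=\partial_x\Psi/(\vt\Psi)$, this yields
\begin{equation}\label{stein}
\vt^{-1}\tilde\E F=\bar J+O(1/T)+\tilde\E\sum_x\psi_xu_x .
\end{equation}

Let $N=\lfloor RT\rfloor$ and $I=(o-N,o+N]$. For large $T$, the $\psi_x$ vanish for $x\notin I$, depend only on the variables in $I$, and satisfy
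\[
|\psi_x|\le\beta:=C_\delta a/T .
\]
Replacing $\Psi$ by $\eta_x$ in the summation by parts shows that $\nu(\psi_x)=\Cov_\nu(F,\eta_x)$. Now $B_x=a_x(p^*-q^*)+O(T^{-2})$ and $a_{x-1}=a_x+O(T^{-2})$. Covariance with $\eta_x$ is differentiation in $\sigma_x$. Thus
\[
\nu(\psi_x)=a_xJ'(\theta_x)-\dot\theta_x\varrho'(\theta_x)+O_\delta(a|\vt|/T)+O(T^{-2}).
\]
We have $Ta_x=-\Theta_z+O(1/T)$ and $T\dot\theta_x=\Theta_\tau-v\Theta_z$. On the other hand, the definitions of $\cD$ and $\Theta$ give
\[
\cD_z=-J'(\Theta)\Theta_z-\varrho'(\Theta)(\Theta_\tau-v\Theta_z).
\]
So $\nu(\psi_x)$ equals $T^{-1}\cD_z(\tau,(x-o)/T)$, up to the errors displayed above.

For $0<|n|\le N$, define the two-sided walk
\[
S_n=\sum_{x=o+1}^{o+n}\psi_x\quad(n>0),\qquad S_n=-\sum_{x=o+n+1}^{o}\psi_x\quad(n<0).
\]
Since $\cD(\tau,0)=0$, summation gives
\begin{equation}\label{drift}
\nu(S_n)=\cD(\tau,n/T)+O_\delta(a|\vt||n|/T)+O(1/T).
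\end{equation}

\smallskip
\emph{Step 4: summation by parts in space.} Adding a particle at $x>o$ replaces $h$ by $h-\ind_{[x,\infty)}$. Adding one at $x\le o$ replaces $h$ by $h+\ind_{(-\infty,x)}$. On each side of $o$, these heights are nondecreasing in $x$. They lie between $h-1$ and $h$ on the right, and between $h$ and $h+1$ on the left.

Now use the monotonicity of $\vt^{-1}\log\Psi$, and the fact that $r\mapsto(e^{\vt r}-1)/\vt$ is increasing. Along the sites with $\eta_x<K$, we find that $u_x\in[-2,0]$ for $x>o$ and $u_x\in[0,2]$ for $x\le o$. Moreover $|u_x|$ is nonincreasing as $x$ moves away from $o$ on either side.

Consequently there are weights $m_n=m_n(\eta)\ge0$, for $0<|n|\le N$, with $\sum_nm_n\le4$, such that for $x\in I$ with $\eta_x<K$,
\[
u_x=-\sum_{n\ge x-o}m_n\quad(x>o),\qquad u_x=\sum_{n<x-o}m_n\quad(x\le o).
\]
Since $\psi_x$ and $u_x$ vanish at full sites,
\begin{equation}\label{abel}
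\sum_x\psi_xu_x=-\sum_nm_nS_n,\qquad \sum_{x\in I}u_x^2\le2\sum_nm_n|n| .
\end{equation}
Put $\ell=\tilde\E\sum_nm_n|n|$.

\smallskip
\emph{Step 5: the walk under the tilted measure.} All the weights $\pi_{\sigma_x}(i)$ are bounded below in terms of $\delta$. Hence each $\pi_{\sigma_x}$ satisfies a logarithmic Sobolev inequality for nearest-neighbor differences, with constant $C_\delta$. This inequality tensorizes \cite[Chapter 5]{Led}. We apply it to the variables in $I$, conditionally on the others. By convexity of the entropy,
\[
\frac{\Ent_\nu\big(\nu(\Psi\mid\eta_I)\big)}{\nu(\Psi)}\le\frac{C_\delta}{\nu(\Psi)}\sum_{x\in I}\nu\big((\partial_x\sqrt\Psi)^2\big)\le C_\delta\vt^2\,\tilde\E\sum_{x\in I}u_x^2\le C_\delta\vt^2\ell .
\]
The left side is the relative entropy of the tilted law of $\eta_I$ with respect to its law under $\nu$.

For $\lambda>0$, let $M_\lambda$ be the positive part of $\max_n[\,|S_n-\nu(S_n)|-4\lambda\beta^2|n|\,]$. The $\psi_x$ with $x$ of a given parity are independent under $\nu$. Apply \eqref{ville} to each side of $o$, each parity and each sign. This gives $\nu(M_\lambda>u)\le8e^{-2\lambda u}$, and so $\nu(e^{\lambda M_\lambda})\le9$. The entropy inequality then gives $\lambda\tilde\E M_\lambda\le\log9+C_\delta\vt^2\ell$. Optimizing in $\lambda$,
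\begin{equation}\label{fluct}
\tilde\E\sum_nm_n|S_n-\nu(S_n)|\le\inf_{\lambda>0}\Big[4\lambda\beta^2\ell+\frac{C_\delta(1+\vt^2\ell)}\lambda\Big]\le C_\delta\frac aT\big(\sqrt\ell+|\vt|\ell\big).
\end{equation}

By Cauchy--Schwarz, $\ell^2\le4\tilde\E\sum_nm_nn^2$. Combine this with $\pm\cD\ge\gamma z^2$, \eqref{drift}, \eqref{abel} and \eqref{fluct}:
\[
\pm\tilde\E\sum_x\psi_xu_x\le-\frac{\gamma\ell^2}{4T^2}+C_\delta\frac aT\big(\sqrt\ell+|\vt|\ell\big)+\frac{C_\varphi}T
\le C_\delta\frac{a^2}\gamma\vt^2+C_\varphi T^{-2/3}.
\]
The last step maximizes over $\ell\ge0$, so the unknown quantity $\ell$ has disappeared.

\smallskip
\emph{Step 6: integration.} Integrate \eqref{deriv} over $[0,T]$, using \eqref{stein} and the jumps from Step 1. This gives
\[
\pm\Big(\vt^{-1}\log\frac{W(0)}{W(T)}-T(\bar J-v\bar\varrho)\Big)\le C_\delta\frac{a^2}\gamma\vt^2T+C_\varphi T^{1/3}.
\]
Taylor expansion gives $\bar J-v\bar\varrho=w-\kappa\vt^2+O(\vt^4)$. Substituting in \eqref{goal} proves the proposition.
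\end{proof}

\subsection{Deterministic initial profiles}

A profile sampled from $\mu_s$ stays close to $T\varphi$. The following random walk estimate is proved in Appendix \ref{a:walk}.

\begin{lemma}\label{l:static}
Fix $\eps>0$ and $R'\ge0$. For $g\sim\mu_s$, put
\[
U^\pm=\max_{|y|\le R'T}\big[\pm\big(g(y)-T\varphi(s/T,y/T)\big)-\eps y^2/T\big].
\]
For large $T$, both $\E e^{|\vt|U^+}$ and $\E e^{|\vt|U^-}$ are bounded by a constant depending on $d$. If the sign in $U^\pm$ is that of $d$, the bound can be taken to be $C(1+|d|)^{3/2}$, with $C$ independent of $d$.
\end{lemma}

\begin{proposition}\label{p:det}
Let $\varphi$ be a supersolution (sign $+$) or a subsolution (sign $-$). Fix $\eps>0$, $R_1\ge0$ and $d>0$. Suppose that $g_0$ is deterministic and
\[
\pm\big(g_0(y)-T\varphi(0,y/T)\big)\le-\eps y^2/T\qquad(|y|\le(R_1+V)T).
\]
Then the following bounds hold for large $T$, uniformly in $g_0$.
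\begin{enumerate}
\item[(a)] There is $C_d$, independent of $T$, such that
\[
\E\exp\Big(dT^{-1/3}\max_{|y|\le R_1T}\big[\pm\big(g_T(y)-T\varphi(1,y/T)\big)-\eps y^2/T\big]\Big)\le C_d .
\]
\item[(b)] For a supersolution and $d\ge1$, with $C$ independent of $d$,
\[
\log\E\exp(-dT^{-1/3}X_T)\ge(\kappa-C_\delta a^2/\gamma)d^3-Cd .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take $\vt=\pm dT^{-1/3}$, and let $\pm Z(g_T)$ be the maximum in the statement. For (b), take $\vt=-dT^{-1/3}$ and $Z(g)=g(0)$. In every case $Z$ satisfies the hypotheses of Proposition \ref{p:comp}. Let $\Gamma(g)$ be the value of $\cE_\vt[Z(g_T)]$ for the process started from $g$.

We claim that, for large $T$,
\begin{equation}\label{locality}
g\le g'\text{ on }\{|y|\le(R_1+V)T\}\quad\Longrightarrow\quad\Gamma(g)\le\Gamma(g')+1 .
\end{equation}
Lowering $g'$ by a constant, we may assume that $g'-g$ is integer valued. Then $g''=\min(g,g')$ is a profile, and $\Gamma(g'')\le\Gamma(g')$. The profiles $g$ and $g''$ agree on the window. By Lemma \ref{l:coupling}(c), the resulting values of $Z(g_T)$ agree outside an event of probability $Ce^{-cT}$.

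By \eqref{poisson}, both values differ from $g(0)$ by at most $CT$ plus a Poisson variable of mean $CT$. Since $\vt\to0$, Cauchy--Schwarz shows that the ratio of their exponential moments is $1+O(e^{-cT/4})$. This proves \eqref{locality}.

Suppose $\varphi$ is a supersolution, and sample $g\sim\mu_0$. On the window we have $g_0\le g+U^-$, with $R'=R_1+V$. So $\Gamma(g)\ge\Gamma(g_0)-1-U^-$. Apply $\cE_\vt$, using Jensen's inequality if $\vt>0$, to get
\[
\Gamma(g_0)\le\cE_\vt[\Gamma(g)]+1+|\vt|^{-1}\log\E e^{|\vt|U^-}.
\]
The term $\cE_\vt[\Gamma(g)]$ is the quantity $\cE_\vt[Z(g_T)]$ of Proposition \ref{p:comp}.

In (a), $Z(\hat g)$ is the variable $U^+$ of Lemma \ref{l:static} at time $T$, with $R'=R_1$. Hence $\Gamma(g_0)\le C_dT^{1/3}$, as required. In (b), $Z(\hat g)=0$ and the sharper bound of Lemma \ref{l:static} applies to $U^-$. Thus
\[
\Gamma(g_0)\le(C_\delta a^2/\gamma-\kappa)d^2T^{1/3}+CT^{1/3}.
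\]
Multiplying by $\vt<0$ gives (b).

For a subsolution we have $g_0\ge g-U^+$ on the window. In the same way,
\[
\Gamma(g_0)\ge\cE_\vt[\Gamma(g)]-1-|\vt|^{-1}\log\E e^{|\vt|U^+}.
\]
Now $Z(\hat g)=-U^-$, so $\Gamma(g_0)\ge-C_dT^{1/3}$. Since $\vt<0$, this is (a).
\end{proof}

\section{Proofs of the height estimates}\label{s:onetime}

\subsection{Parabolic barriers}

Given $R_1$, choose a smooth function $Q$ that equals $z^2$ for $|z|\le R_1+V$, is positive for $z\ne0$, and is constant for $|z|\ge R_1+V+1$. For $|\sigma|\le3$, consider
\begin{equation}\label{parab}
\varphi(\tau,z)=\eps(\sigma\pm\tau)Q(z).
\end{equation}
For small $\eps$, this is admissible with $R=R_1+V+2$ and $\delta=\rho_*/2$. By \eqref{curv}, $\cD=\pm\eps Q+O(\eps^2Q)$. So the sign $+$ gives a supersolution and the sign $-$ gives a subsolution. In both cases $a\le C\eps$ and $\gamma\ge c\eps$, so that
\begin{equation}\label{small}
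a^2/\gamma\le C\eps .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:para}]
Apply Proposition \ref{p:det}(a) to the subsolution $\eps(-2-\tau)Q$.
\end{proof}

\subsection{Envelopes for the step}

\begin{proof}[Proof of Theorem \ref{t:env}]
\emph{Upper envelope.} For $0<\delta\le\rho_*/4$, choose a smooth $\Phi$ with $\Phi(0)=\Phi'(0)=0$ and $0\le\Phi''\le1$. Require $\Phi''=1$ on $[\rho-K+2\delta,\rho-2\delta]$, and $\Phi''=0$ outside $[\rho-K+\delta,\rho-\delta]$. Then
\begin{equation}\label{approx}
0\le\Lambda(z)-\Phi(z)\le2\delta|z|\,\ind_{\{|z|\ge\rho_*/2\}} .
\end{equation}
Let $\varphi(\tau,z)=\beta\,\Phi(z/\beta)$, where $\beta=\beta(\tau)=b(1+5\tau)/2$. This function is admissible. With $\zeta=z/\beta$,
\[
\cD=-\frac{5b}2\int_0^\zeta u\,\Phi''(u)\,du+\cH(\Phi'(\zeta))\ge(c-Cb)\min(\zeta^2,1),
\]
where $c$ and $C$ do not depend on $\delta$. Fix $b$ so small that $c-Cb>0$. Then $\varphi$ is a supersolution.

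Let $R_1=2Kb+1$. At $\tau=0$ we have $\beta=b/2$, and at $\tau=1$ we have $\beta=3b$. By \eqref{Lgap} and \eqref{approx}, we can fix $\delta$ and $\eps$ so small that
\[
\Lambda_b(z)+\eps z^2\le\varphi(0,z),\qquad \varphi(1,z)+\eps z^2\le\Lambda_{2b}(z)\qquad(|z|\le R_1+V).
\]
Put $E_t=\sup_y[g_t(y)-\Lambda_{bt}(y)]$. The supremum defining $E_{2T}$ is attained in $|y|\le R_1T$, because $\Lambda_{2bT}$ has the extreme slopes beyond $2KbT$. Restart at time $T$, and apply Proposition \ref{p:det}(a) with $d=1$ to the profile $g_T-E_T$. This gives
\[
\|E_{2T}-E_T\|_+\le CT^{1/3}\qquad(T\ge T_0).
\]
For $1\le t\le2T_0$ we have $E_t\le X_t+C$, so $\|E_t\|_+\le C$ by \eqref{poisson}. Summing over dyadic times gives $\|E_t\|_+\le Ct^{1/3}$ for all $t\ge1$.

\emph{Lower envelope.} For step data, $h_t$ agrees with $h_0$ far from the origin. The constraint on its increments then forces $h_t\ge h_0$. Hence $g_t\ge\Lambda_0-C_3t$ for $t\ge1$, with some constant $C_3$. This already settles bounded $t$.

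Let $R_1=(C_3+1)/\rho_*$. Choose $\eps$ so small that $\eps(3-\tau)Q$ is a subsolution and $4\eps z^2\le\Lambda_0(z)$ for $|z|\le R_1+V$. Proposition \ref{p:det}(a) gives, for large $t$,
\[
\Big\|\max_{|y|\le R_1t}\big[\eps y^2/t-g_t(y)\big]\Big\|_+\le Ct^{1/3}.
\]
Take $B=\max\{2b,\,1/\eps,\,R_1^2\}$. Then $\Lambda_{Bt}(y)\le\eps y^2/t$, which handles $|y|\le R_1t$. The difference $\Lambda_0-\Lambda_B$ is nondecreasing away from $0$ on each half-line, and at $\pm R_1$ it is at least $\rho_*R_1-1/2\ge C_3$. So $g_t(y)\ge\Lambda_{Bt}(y)$ for $|y|\ge R_1t$.
\end{proof}

\subsection{The left tail}

\begin{proof}[Proof of Proposition \ref{p:tail}]
Take $R_1=0$ and the supersolution $\eps(2+\tau)Q$. By \eqref{small}, we can fix $\eps$ so that $C_\delta a^2/\gamma\le\kappa/2$. Write $t=T'+T$, where $T'=T/(2b\eps)$.

By Theorem \ref{t:env}, with probability at least $1/2$ we have $g_{T'}(y)\le\eps y^2/T+CT^{1/3}$ for all $y$. On this event, restart at time $T'$ and apply Proposition \ref{p:det}(b). For each $d\ge1$ and all large $t$,
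\[
\E\exp(-dT^{-1/3}X_t)\ge\tfrac12\exp\big(\kappa d^3/2-Cd\big),
\]
with $C$ independent of $d$.

The ratio $t/T$ is a constant. Given $M$, fix $d$ so large that the right side is at least $2\exp(dM(t/T)^{1/3})$. Since $\Lambda_0\ge0$, Proposition \ref{p:para} bounds $\E\exp(-2dT^{-1/3}X_t)$ by a constant for all large $t$. The Paley--Zygmund inequality now gives $\Pp(X_t\le-Mt^{1/3})\ge c_M$.
\end{proof}

\appendix

\section{Properties of the basic coupling}\label{a:coupling}

\begin{proof}[Proof of Lemma \ref{l:coupling}]
Over a bounded time interval, the bonds without marks cut $\Z$ into finite pieces. It is therefore enough to check (a) and (b) one mark at a time.

(a) We may assume that $h'-h$ is integer valued. Suppose $h\le h'$ and $h(x)=h'(x)$. Then $\eta_x\le\eta'_x$ and $\eta_{x+1}\ge\eta'_{x+1}$. By (A1), a mark that raises $h(x)$ also raises $h'(x)$, and a mark that lowers $h'(x)$ also lowers $h(x)$.

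(b) Let $e=\eta^1-\eta$. The claim is that no negative entry of $e$ lies to the left of a positive entry. This holds at time zero. A mark changes $e$ only if exactly one process jumps. It then moves one unit of $e$ from a site $x$ to a neighbor $x'$. By (A1), this requires $e_x>0$ or $e_{x'}<0$. In the first case a positive unit moves one step, and in the second a negative unit does. A unit that lands on an entry of the opposite sign cancels against it. Neither move can reverse the order of the signs.

(c) A disagreement can enter the smaller window only along a chain of at least $(V-|v|)T-2$ consecutive bonds carrying marks at increasing times. For large $V$, such a chain has probability at most $Ce^{-cT}$.

(d) Harris's theorem \cite{Har} states that a monotone Markov chain on a finite partially ordered set, all of whose jumps are between comparable states, preserves the class of measures with positive correlations. Suppress all marks outside $[-n,n]$. The resulting height process satisfies these hypotheses by (a), and it starts from a point mass. For step data it coincides with the original process up to time $t$, with probability tending to one as $n\to\infty$.
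\end{proof}

\section{Random walk estimate}\label{a:walk}

\begin{proof}[Proof of Lemma \ref{l:static}]
Put $S(y)=g(y)-T\varphi(s/T,y/T)$. On each side of the origin, $S$ has independent bounded increments with means $O(|\vt|)$. Apply \eqref{ville} with $\lambda=|\vt|$, and use $C|\vt||y|-\eps y^2/T\le C'\vt^2T$. This gives the first assertion.

For the second, let $\eta$ be the occupation variable at $o_s+y$ for some $y>0$, and let $\theta=\theta_{o_s+y}(s)$. Then $\eta$ has parameter $\theta+\vt/2$, and
\[
\log\E e^{\vt(\rho-\eta)}=\vt\rho+A(\theta-\vt/2)-A(\theta+\vt/2)=\vt(\rho-\varrho(\theta))+O(|\vt|^3).
\]
The computation on the left of the origin is the same. Summing over sites, for $|y|\le R'T$,
\[
\log\E e^{\vt S(y)}\le C|\vt|+C|\vt|^3|y|\le1+\frac{\eps|\vt|y^2}{2T}.
\]
The last inequality holds for large $T$, because $|\vt|^5T\to0$.

Cut each half-line into blocks of length $\lceil\vt^{-2}\rceil$. Let $y_k$ be the endpoint of the $k$th block that is nearer to the origin. By \eqref{ville}, the maximum of $e^{\vt(S(y)-S(y_k))}$ over the block has mean at most $C$, and it is independent of $S(y_k)$. When the sign in $U^\pm$ is that of $d$, it follows that
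\[
\E e^{|\vt|U^\pm}\le C\sum_{k\ge0}\exp\Big(-\frac{\eps k^2}{2|d|^3}\Big)\le C(1+|d|)^{3/2}.\qedhere
\]
\end{proof}

\end{document}
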